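\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corA}{Corollary A}
\newtheorem*{conjE}{Conjecture (E)}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\A}{\mathbf A}
\newcommand{\F}{\mathbf F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\fp}{\mathfrak p}
\newcommand{\eps}{\varepsilon}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\tr}{\mathrm{tr}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
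\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\diag}{diag}
\newcommand{\step}[1]{\par\medskip\noindent\underline{#1}.}

\title[Zero-cycles on Kummer varieties]{On the local-global principle for zero-cycles on Kummer varieties: products of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A conjecture of Colliot-Th\'el\`ene, Sansuc, Kato and Saito asserts that the Brauer group governs the local-global principle for zero-cycles. We prove it for the Kummer variety of a product of $g\geq 2$ elliptic curves over $\Q$ whose mod $p$ Galois representations are large and independent. This covers $100\%$ of such products in each dimension, and for $g=2$ the varieties are K3 surfaces. Nothing is assumed about Tate--Shafarevich groups or about rational points. The zero-cycles come from Heegner points over anticyclotomic towers.
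\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The global zero-cycles on a smooth projective variety over a number field are expected to approximate every family of local zero-cycles that the reciprocity law allows. Let $Y$ be such a variety over $\Q$, and put $Y_v=Y_{\Q_v}$ and
$$\CH_{0,\A}(Y)=\prod_{v<\infty}\CH_0(Y_v)\times \CH_0(Y_\R)/N_{\C/\R}\CH_0(Y_\C).$$
For an abelian group $N$, let $\widehat N=\varprojlim_n N/n$. The expectation is due to Colliot-Th\'el\`ene--Sansuc \cite{CTS}, Kato--Saito \cite{KS} and Colliot-Th\'el\`ene \cite{CT}. We use the formulation of van Hamel and Wittenberg \cite[\S1.1]{Wi}.

\begin{conjE}
The complex
$$\widehat{\CH_0(Y)}\longrightarrow\widehat{\CH_{0,\A}(Y)}\longrightarrow\Hom(\Br(Y),\Q/\Z)$$
given by the Brauer--Manin pairing is exact.
\end{conjE}

The conjecture is known for curves whose Jacobian has finite Tate--Shafarevich group, and for many fibrations into rationally connected varieties (see \cite{Wi} and \cite{HW}). Much less is known when $Y$ carries a holomorphic $2$-form. K3 surfaces are the basic test case.

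Let $g\geq2$, let $E_1,\dots,E_g$ be elliptic curves over $\Q$ and put $A=\prod_i E_i$. The Kummer variety $Y$ of $A$ is the quotient by $\pm1$ of the blow-up of $A$ along $A[2]$. It is smooth and projective of dimension $g$, and it is a K3 surface if $g=2$. Let $A_0(Y)\subset\CH_0(Y)$ be the subgroup of classes of degree zero. For a prime $p$, consider the hypothesis:

\medskip
\noindent(big$_p$) The image of $G_\Q$ in $\prod_i\GL(E_i[p])$ contains $\prod_i\SL(E_i[p])$.

\begin{thmA}
Let $Y$ be the Kummer variety of a product of $g\geq 2$ elliptic curves over $\Q$.
\begin{enumerate}
\item If {\rm(big$_p$)} holds for a prime $p$, then the map
$$A_0(Y)\longrightarrow\prod_{v\leq\infty}A_0(Y_v)/p^m$$
is surjective for every $m\geq1$.
\item If {\rm(big$_p$)} holds for all primes $p$, then Conjecture {\rm(E)} holds for $Y$.
\end{enumerate}
\end{thmA}

The prime $p=2$ is allowed, and there is no condition on the reduction or the rank of the curves. To count $g$-tuples of elliptic curves, we use the equations $y^2=x^3+a_ix+b_i$ with integers $|a_i|\leq X^2$ and $|b_i|\leq X^3$, and let $X\to\infty$.

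\begin{corA}
For each $g\geq2$, Conjecture {\rm(E)} holds for the Kummer varieties of $100\%$ of the products of $g$ elliptic curves over $\Q$. It also holds for the K3 surface with affine equation
$$z^2=(4x^3-4x+1)(4y^3+4y^2+1).$$
\end{corA}

Under the hypothesis of part (2), the target of the map in part (1) can be arbitrarily large (\S\ref{ss:cor}). So global cycles have to be constructed.

The proof runs as follows. The group $A_0(Y_v)$ is generated by symbols of points on a common quadratic twist of the $E_i$ over a finite extension of $\Q_v$. We realise that extension as a completion of a totally real field $F$. We then need global points with prescribed local classes on all the curves at once. Twisting can produce one-dimensional Selmer groups with the right generators, but it does not show that the generators come from points. We therefore twist by a product of two ring class characters of a CM extension of $F$. The first has order $p$ and shapes the residual Selmer groups. The second lies high in an anticyclotomic $\Z_p$-tower. It leaves those groups unchanged along a subsequence, and it makes the Heegner points non-zero. The resulting points are controlled only modulo $1-\zeta$, for a root of unity $\zeta$ of large $p$-power order. This is enough because symbols are multilinear: a linear relation satisfied by all global cycles has a leading term in the $(1-\zeta)$-adic filtration, and that term only sees residual classes.

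Ieronymou \cite{Ie} and Balestrieri--Newton \cite{BN} proved local-global statements for zero-cycles on K3 surfaces and Kummer varieties, assuming the corresponding conjectures for rational points over finite extensions. The closest unconditional results are those of Gazaki \cite{Ga} and Gazaki--Love \cite{GL}. They concern one prime $p$ at a time, either when the local groups vanish, or for certain CM self-products with a suitable rational point. We know of no published case of the full Conjecture (E) for a K3 surface.

Several of our tools have a history. Twisting a pair of curves until each Selmer group is generated by a chosen class is Swinnerton-Dyer's method. Harpaz--Skorobogatov \cite{HS} apply it to Kummer varieties, assuming finiteness of Tate--Shafarevich groups. Our treatment of Selmer groups of dihedral twists follows Mazur--Rubin \cite{MR} and Klagsbrun--Mazur--Rubin \cite{KMR}, with Kolyvagin's auxiliary primes. The idea of realising Selmer classes through Heegner points in an anticyclotomic tower is due to \c{C}iperiani--Wiles \cite{CW}. The non-triviality theorem in \S\ref{s:heegner} is a variant of results of Cornut--Vatsal \cite{CV} and Aflalo--Nekov\'a\v r \cite{AN}, and we prove it in the form we need. The reduction to a short sum of CM values is Hida's \cite{Hi}, and was applied to Heegner points by Burungale \cite{Bu}. The use of the Andr\'e--Oort conjecture is Cornut's \cite{Co}.

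Theorem A does not treat isogenous factors, Kummer varieties of non-trivial $2$-coverings, or base fields other than $\Q$.

In \S\ref{s:kummer} we introduce the symbols and reduce Theorem A to a statement modulo $p$. Heegner points are the subject of \S\ref{s:heegner}. In \S\ref{s:selmer} we construct points with prescribed local classes. Theorem A and Corollary A are proved in \S\ref{s:proof}.

\medskip
\noindent\textbf{Notation.}
We write $G_k$ for the absolute Galois group of a field $k$. For a number field $F$ and a finite set of places $S$, let $F_S$ be the maximal extension unramified outside $S$. By Poitou--Tate duality we mean the following statement \cite[I.4.10]{Mi}. Let $N$ be a finite $\F_p[G_F]$-module, and let $S$ contain the infinite places, the places above $p$ and those where $N$ ramifies. Then the images of $H^1(F_S/F,N)$ and $H^1(F_S/F,\Hom(N,\mu_p))$ in the sums of the local groups over $S$ are exact annihilators of each other.

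\section{Kummer varieties and zero-cycles}\label{s:kummer}

This section describes generators of the Chow group and reduces Theorem A to a statement modulo $p$.

\subsection{Symbols}
Let $k$ be a field of characteristic zero and $Y$ the Kummer variety of $A=E_1\times\dots\times E_g$ over $k$. Let $L/k$ be a finite extension and $d\in L^\times$. The quadratic twist $A^d=\prod_iE_i^d$ over $L$ has Kummer variety $Y_L$. Since $\CH_0$ is unchanged by blowing up, there is a push-forward
$$\rho:\CH_0(A^d)\longrightarrow\CH_0(Y_L)\longrightarrow\CH_0(Y).$$
For a non-empty set $I\subset\{1,\dots,g\}$ and points $a_i\in E_i^d(L)$, $i\in I$, define the \emph{symbol}
$$\langle a_i\rangle_{L/k}=\rho(z_1\times\dots\times z_g)\in A_0(Y),\qquad
z_i=\begin{cases}[a_i]-[0]&i\in I,\\ [0]&i\notin I.\end{cases}$$
For a finite \'etale $k$-algebra $L$, we sum over its factors. The map $a\mapsto[a]-[0]$ is a homomorphism into $\CH_0(E_i^d)$, so the symbol is additive in each entry. It commutes with extension of $k$ and with norms, and it satisfies the projection formula.

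\begin{lm}\label{l:gen}
A symbol vanishes if all its entries, with at most one exception, are $2$-torsion points. The group $A_0(Y)$ is generated by the symbols with $|I|\geq2$.
\end{lm}

\begin{proof}
Consider a curve in $A^d$ along which one coordinate varies and the others are fixed $L$-rational $2$-torsion points. It is stable under $-1$, so its strict transform maps to $Y_L$ through $\mathbf P^1_L$. Hence $\rho$ takes the same value on all its $L$-points. This gives the first assertion, which includes the case $|I|=1$.

The exceptional divisor of $Y$ above $0$ is $\mathbf P^{g-1}_k$. Let $o$ be the class of a rational point on it. By the moving lemma, $\CH_0(Y)$ is generated by closed points $y$ of $(A\smallsetminus A[2])/\pm1$. If $L$ is the residue field of $y$, then $y$ lifts to a point $(a_i)\in A^d(L)$ for some $d$. Write $[a_i]=[0]+([a_i]-[0])$ and expand the product. This expresses $[y]-[L:k]o$ as a sum of symbols.
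\end{proof}

\subsection{Reduction modulo $p$}
We now take $Y$ over $\Q$.

\begin{lm}\label{l:good}
If $v=\infty$, or if $v\nmid2p$ is a prime of good reduction for $A$, then $A_0(Y_v)/p=0$.
\end{lm}

\begin{proof}
Consider a symbol with $|I|\geq2$ over a finite extension $L/\Q_v$. Suppose first that $v$ is finite and $L(\sqrt d)/L$ is unramified, so that the $E_i^d$ have good reduction. One entry becomes divisible by $p$ over an unramified extension of $L$. A second entry is a norm from that extension, by Lang's theorem. By the projection formula the symbol is divisible by $p$.

In the remaining cases, $E_i^d(L)$ is the sum of a $p$-divisible subgroup and its $2$-torsion. This is clear if $v=\infty$. If $v$ is finite, an element of inertia acts by $-1$ on the prime-to-$v$ torsion. So $E_i^d(L)$ is the product of a pro-$v$ group and a group killed by $2$. Lemma \ref{l:gen} now applies.
\end{proof}

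\begin{lm}\label{l:red}
Theorem A follows from the case $m=1$ of its part {\rm(1)}.
\end{lm}

\begin{proof}
Put $N=\prod_vA_0(Y_v)$. If $A_0(Y)\to N/p$ is onto for each $p\mid n$, then $A_0(Y)\to N/n$ is onto. This gives part (1).

The class $o$ splits $\CH_{0,\A}(Y)$ as $(\prod_{v<\infty}\Z\times\Z/2)\oplus N'$, where $N'$ is a quotient of $N$. In the situation of part (2), $A_0(Y)\to N'/n$ is onto for all $n$. By successive approximation along the integers $n!$, the map $\widehat{A_0(Y)}\to\widehat{N'}$ is onto. Now take an element of $\widehat{\CH_{0,\A}(Y)}$ orthogonal to $\Br(Y)$. It is orthogonal to $\Br(\Q)$, so by class field theory its local degrees come from a single $e\in\widehat\Z$. After subtracting $e\cdot o$, it lies in $\widehat{N'}$.
\end{proof}

\section{Anticyclotomic Heegner points}\label{s:heegner}

In this section we show that almost all characters in an anticyclotomic family occur in the Mordell--Weil group. The argument is in \S\ref{ss:nontriv}, and the density statement it uses is in \S\ref{ss:density}.

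\subsection{Non-triviality}\label{ss:nontriv}
Let $F$ be a totally real field, $M/F$ a CM quadratic extension and $\eps$ its quadratic character. We assume:

\medskip
\noindent(spl) There is a place $P$ of $F$ which splits in $M$ and has $F_P=\Q_p$.
\medskip

Fix $P$. Let $\A_f$ be the finite adeles of $F$ and $T$ the torus $M^\times/F^\times$ over $F$. The group $T(F)$ is discrete in $T(\A_f)$. Class field theory identifies $\cG=T(\A_f)/T(F)$ with $\Gal(M^{\rm rc}/M)$, where $M^{\rm rc}$ is the union of the ring class fields of $M$.

Let $C$ be the maximal compact subgroup of $T(\A_f^P)$. It contains $T(F_w)$ for every finite place $w$ not split in $M$, and it injects into $\cG$. The map from $\Z_p^\times\subset T(F_P)=\Q_p^\times$ to $\cG/C$ has finite kernel and cokernel. Let $\Delta\subset\cG$ be the preimage of the torsion subgroup of $\cG/C$. Then $\Delta/C$ is finite and $\Gamma=\cG/\Delta\simeq\Z_p$. Let $M_\infty/M$ be the corresponding $\Z_p$-extension. It is dihedral over $F$ and unramified outside $P$. A place of $M$ above a non-split place of $F$ splits completely in it.

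Let $E$ be a modular elliptic curve over $F$, with cuspidal automorphic representation $\pi$ of $\PGL_2$. Let $\Sigma(E)$ be the set of finite non-split places $w$ such that $\pi_w$ has no non-zero $T(F_w)$-invariant vector. At a non-split place, a principal series contains every character of $T(F_w)$. So $\Sigma(E)$ consists of places of bad reduction. We assume the Heegner hypothesis:

\medskip
\noindent(Hg) The integer $[F:\Q]+|\Sigma(E)|$ is odd.

\begin{thm}\label{t:heegner}
Let $\chi$ be a finite order character of $\cG$. Suppose that $\chi$ is trivial on $T(F_w)$ for every non-split place $w$ of bad reduction for $E$. Then, for all but finitely many finite order characters $\nu$ of $\Gamma$, the $\chi\nu$-eigenspace of $E(M^{\rm rc})\otimes\C$ is non-zero.
\end{thm}

\begin{proof}
Let $B$ be the quaternion algebra over $F$ ramified at $\Sigma(E)$ and at all real places but one. It exists by (Hg), and $M$ embeds in it. Let $G=B^\times/F^\times\supset T$, and let $X_U$ be the Shimura curve of level $U\subset G(\A_f)$. For a fixed point $z_0\in\C\smallsetminus\R$ of $T(F)$, put $x(h)=[z_0,h]\in X_U(M^{\rm rc})$ for $h\in G(\A_f)$. With a suitable normalisation of the reciprocity map, $t\in\cG$ sends $x(h)$ to $x(th)$.

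Let $\Pi$ be the direct limit over $U$ of the groups of $F$-morphisms $X_U\to E$ normalised by the Hodge class, tensored with $\Q$. Then $\Pi\otimes\C$ is the finite part of the Jacquet--Langlands transfer of $\pi$ \cite[\S3.2]{YZZ}. A non-zero element of $\Pi$ is non-constant on every geometric component, since $G_F$ permutes the components transitively.

There is a non-zero vector $\phi^P$ in the prime-to-$P$ part of $\Pi\otimes\C$ on which $C$ acts by $\chi$. At the bad non-split places, this is the dichotomy of Tunnell and Saito \cite{Tu}, \cite{Sa}: a character of $T(F_w)$ occurs in exactly one of $\pi_w$ and its transfer to the division algebra. At the other non-split places, $\pi_w$ is a principal series. At split places we use the Kirillov model. The spherical vector serves at almost all places.

\step{A short sum}
Suppose that the eigenspace vanishes for infinitely many $\nu$. Fix $r\geq2$ such that $p^r$ is divisible by the $p$-part of the order of $\chi$. Let $\nu$ be one of these characters, of large order $p^m$. For $a\equiv1\pmod{p^r}$, the character $\chi\nu^a$ is conjugate to $\chi\nu$ under $\operatorname{Aut}(\C)$, so its eigenspace vanishes too. These are all the characters of $\cG$ which agree with $\chi\nu$ on the preimage $H$ of $p^{m-r}\Gamma$. Hence $\chi\nu|_H$ does not occur in $E(M^{\rm rc})\otimes\C$.

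We have $H=\Delta\times(1+p^s\Z_p)$, where $s-m$ is independent of $m$. For large $m$, the character $\chi$ is trivial on the second factor, and $\nu(1+p^sa)=\psi(a/p^r)$ for a faithful character $\psi$ of $p^{-r}\Z_p/\Z_p$. Passing to an infinite subset, we may assume that $\psi$ is fixed.

Identify $G(F_P)$ with $\PGL_2(\Q_p)$ so that $u\in T(F_P)$ becomes $\diag(u,1)$. Put $n(y)=\left(\begin{smallmatrix}1&y\\0&1\end{smallmatrix}\right)$ and $h_s=n(p^{-s-r})$. The Kirillov model contains a vector $\phi_P\neq0$ with $n(y)\phi_P=\psi(y)\phi_P$ for $y\in p^{-r}\Z_p$. Put $\phi=\phi^P\otimes\phi_P$. For $u=1+p^sa$ we have
$$\diag(u,1)\,h_s=h_s\,n(a/p^r)\diag(u,1).$$
So, for large $s$, the group $C\times(1+p^s\Z_p)$ acts on $\phi(x(h_s))$ by $\chi\nu$. Let $D\subset T(\A_f)$ be a set of representatives of $\Delta/C$. Projecting to the $\chi\nu|_H$-eigenspace gives
\begin{equation}\label{e:short}
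\sum_{\delta\in D}\chi(\delta)^{-1}\phi(x(\delta h_s))=0\qquad\text{for infinitely many }s.
\end{equation}

\step{Contradiction}
Apply to \eqref{e:short} a $\Q$-linear form $\C\to\Q$ which does not kill all the vectors $\chi(\delta)^{-1}\phi\in\Pi\otimes\C$, and clear denominators. We obtain morphisms $\phi_\delta:X_U\to E$ such that $\sum_\delta\phi_\delta(x(\delta h_s))$ is torsion for infinitely many $s$. At least one $\phi_\delta$ is non-constant on every component.

All the points $x(\delta h_s)$ are fixed by $C\cap U$. In the fixed field of this group, a non-split place has finite decomposition group. So that field embeds in a local field, and $E$ has finite torsion over it. We may therefore assume that the sum is independent of $s$. We may also assume that each $x(\delta h_s)$ stays in a fixed geometric component $X_\delta$. The tuples $(x(\delta h_s))_\delta$ then lie in a proper closed subset of $\prod_\delta X_\delta$. This contradicts Lemma \ref{l:density} below.
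\end{proof}

\subsection{Zariski density}\label{ss:density}
We keep the notation of the preceding proof. We use the Andr\'e--Oort conjecture for Hecke orbits, proved by Klingler, Ullmo and Yafaev (\cite[Thm.~1.2.1]{KY}, \cite{UY}). It states that the Zariski closure of a set of special points in a single Hecke orbit is a finite union of special subvarieties.

\begin{lm}\label{l:density}
If the tuples $(x(\delta h_s))_{\delta\in D}$ lie in $\prod_\delta X_\delta$ for an infinite set of integers $s\geq0$, then these tuples are Zariski dense in $\prod_\delta X_\delta$.
\end{lm}

\begin{proof}
Otherwise a proper special subvariety contains the tuples for infinitely many $s$. On such a subvariety, either some coordinate is constant, or two coordinates are related by a Hecke correspondence. This follows from Goursat's lemma. Indeed, an automorphism of $\Res_{F/\Q}G$ preserves the unique non-compact real factor, so it is defined over $F$ and hence inner.

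The stabiliser of $z_0$ in $G(F)$ is $T(F)$, and the cosets $T(F_P)h_s$ leave every compact subset of $G(F_P)$. So no coordinate is constant. Thus there are $\delta\neq\delta'$ in $D$, a compact set $K\subset G(\A_f)$ and elements $b_s\in T(F)$ with
$$b_s\delta h_s\in\delta'h_sK\qquad\text{for infinitely many }s.$$
The $b_s$ are bounded away from $P$. Let $y_s\in\Q_p^\times$ be the $P$-component of $b_s\delta/\delta'$. The matrices
$$h_s^{-1}\diag(y_s,1)h_s=\begin{pmatrix}y_s&(y_s-1)p^{-s-r}\\0&1\end{pmatrix}$$
are bounded in $\PGL_2(\Q_p)$, so $y_s\to1$. Hence the $b_s$ are bounded in $T(\A_f)$ and take finitely many values. It follows that $y_s=1$ for some $s$.

For this $s$, the element $t=b_s\delta/\delta'$ lies in $T(\A_f^P)$ and maps to $\Delta$. Some power of $t$ therefore lies in $C\cdot T(F)$. That power lies in $C$, since $T(F)$ injects into $T(F_P)$. As $T(\A_f^P)/C$ is torsion-free, we get $t\in C$. This contradicts $\delta\neq\delta'$.
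\end{proof}

\section{Dihedral twists and Selmer groups}\label{s:selmer}

In this section we construct points with prescribed local classes on twists of several elliptic curves at once. The twists are defined in \S\ref{ss:setup} and modified in \S\ref{ss:aux}. The points are obtained in \S\ref{ss:points}.

\subsection{Setup}\label{ss:setup}
Let $F$, $M$, $P$ and $M_\infty$ be as in \S\ref{ss:nontriv}. Let $(E_i)_{i\in I}$ be a finite family of modular elliptic curves over $F$ satisfying (Hg). Put $V_i=E_i[p]$, and let $F(V)$ be the field cut out by all the $V_i$. Let $M'=M$ if $p$ is odd, and let $M'$ be the first layer of $M_\infty/M$ if $p=2$. We assume:

\medskip
\noindent(ind) The group $\Gal(F(V)/F)$ contains $\prod_i\SL(V_i)$, and $M'\cap F(V)=F$.
\medskip

Put $\Omega=M'F(V)$ and $V_{i,j}=V_i\otimes\eps^j$. For $p=2$ we have $V_{i,j}=V_i$ for all $j$.

\begin{lm}\label{l:cheb}
Fix $i\in I$ and $\sigma\in G_F$. Let $N$ run over $V_{i,0}$ and $V_{i,1}$ if $p$ is odd, and let $N=V_i$ if $p=2$. For each $N$, let $H_N\subset H^1(F,N)$ be a finite subgroup and $f_N:H_N\to N/(\sigma-1)N$ a linear map. Then infinitely many primes $q$ have a Frobenius element equal to $\sigma$ on $\Omega$ such that, for each $N$, the localisation
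$$H_N\longrightarrow H^1_\ur(F_q,N)=N/(\sigma-1)N$$
equals $f_N$.
\end{lm}

\begin{proof}
The group $\Gal(\Omega/F)$ has a normal subgroup of order prime to $p$ with no non-zero fixed vector in $N$. It is $\{\pm1\}\subset\SL(V_i)$ for odd $p$, and the subgroup of order $3$ of $\SL(V_i)$ for $p=2$. So $H^1(\Gal(\Omega/F),N)=0$.

The modules $N$ are absolutely irreducible and pairwise non-isomorphic by (ind). A proper submodule of $\prod_N\Hom(H_N,N)$ is therefore killed by evaluation at some non-zero class. Hence the evaluation map $G_\Omega\to\prod_N\Hom(H_N,N)$ is onto. For $\gamma\in G_\Omega$ and a cocycle $c$ we have $c(\gamma\sigma)=c(\gamma)+c(\sigma)$. Now apply the Chebotarev density theorem to a suitable $\gamma\sigma$.
\end{proof}

Fix a finite place $w_0$ not split in $M$. Fix a finite set $S$ containing $w_0$, the infinite places, the places above $p$, those ramified in $M$ and those of bad reduction for some $E_i$. Put
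$$W_{i,j}=\bigoplus_{w\in S}H^1(F_w,V_{i,j}).$$
By Lemma \ref{l:cheb} with $\sigma=1$, we may enlarge $S$ so that
\begin{equation}\label{e:inj}
\loc_S:H^1(F_S/F,V_{i,j})\longrightarrow W_{i,j}\quad\text{is injective for all }i,j.
\end{equation}

A decomposition group at $w_0$ in $\Gal(M_\infty/F)$ has order $2$. Let $\tau$ be its generator, so that $\Gal(M_\infty/F)=\Z_p\rtimes\langle\tau\rangle$. Projection to $\Z_p$ is a cocycle $\xi:G_F\to\Z_p(\eps)$ which vanishes on $G_{F_{w_0}}$. We call a cocycle $\eta:G_F\to\F_p(\eps)$ \emph{admissible} if its class is trivial at every $w\in S$.

Let $n\geq2$, $\zeta=e^{2\pi\sqrt{-1}/p^n}$, $\zeta_p=\zeta^{p^{n-1}}$, $\cO=\Z[\zeta]$ and $\fp=(1-\zeta)$. Given an admissible $\eta$, let $G_F$ act on $\Q(\zeta)$ by
\begin{equation}\label{e:action}
\sigma*x=\zeta^{\xi(\sigma)}\zeta_p^{\eta(\sigma)}\cdot
\begin{cases}x&\eps(\sigma)=1,\\ \bar x&\eps(\sigma)=-1.\end{cases}
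\end{equation}
Each lattice $\fp^j$, $j\in\Z$, is stable. The basis $(1-\zeta)^j$ identifies $\fp^j/\fp^{j+1}$ with $\F_p(\eps^j)$.

Let $B_{i,j}=E_i\otimes\fp^j$ be the twisted abelian variety over $F$ \cite{MRS}. It depends on $n$ and $\eta$, and its points over a field $k\supset F$ are $(E_i(\bar k)\otimes\fp^j)^{G_k}$. The inclusion of lattices gives an isogeny $B_{i,j+1}\to B_{i,j}$ with kernel $V_{i,j}$, and so a Kummer map
$$\kappa:B_{i,j}(k)\longrightarrow H^1(k,V_{i,j})$$
whose kernel is the image of $B_{i,j+1}(k)$. Let $\cL_{i,j,w}=\kappa(B_{i,j}(F_w))$. Let $\Sel_{i,j}\subset H^1(F,V_{i,j})$ be the Selmer group defined by these local conditions.

Multiplication by $\varpi=(1-\zeta)(1-\zeta^{-1})$ is an isomorphism $B_{i,j}\simeq B_{i,j+2}$. So $\cL_{i,j,w}$ and $\Sel_{i,j}$ depend on $j$ only modulo $2$. If $w\notin S$ and $\eta$ is unramified at $w$, then $B_{i,j}$ has good reduction at $w$ and $\cL_{i,j,w}=H^1_\ur(F_w,V_{i,j})$.

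If $w\in S$, then $\eta=(\eps-1)c$ on $G_{F_w}$ for some $c\in\F_p$. Multiplication by $\zeta_p^c$ carries the action \eqref{e:action} of $G_{F_w}$ for $\eta$ to the action for $\eta=0$, and it is the identity on $\fp^j/\fp^{j+1}$. We use it to identify the two twists over $F_w$. In particular, $\cL_{i,j,w}$ is independent of $\eta$ for $w\in S$.

\begin{lm}\label{l:dual}
Under the local Tate pairing induced by the Weil pairing, the exact annihilator of $\cL_{i,j,w}$ is $\cL_{i,j,w}$ if $p$ is odd, and $\cL_{i,j+1,w}$ if $p=2$.
\end{lm}

\begin{proof}
The form $\Tr(x\bar y)$ is $G_F$-invariant. It identifies the dual of $\fp^j$ with $\fp^{-j-e}$, where $\fp^e$ is the different of $\cO$. So the dual of $B_{i,j+1}\to B_{i,j}$ is $B_{i,-j-e}\to B_{i,-j-e-1}$. The integer $e=p^{n-1}(np-n-1)$ is odd for odd $p$, and even for $p=2$. By Schur's lemma, the pairing between the two kernels is a non-zero multiple of the Weil pairing. By Tate's local duality for abelian varieties \cite[I.3]{Mi}, the Kummer images of dual isogenies are exact annihilators.
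\end{proof}

\begin{lm}\label{l:rank}
Fix an admissible $\eta$. For all large $n$ and all $i,j$, if $\Sel_{i,j+1}=0$ then $\kappa(B_{i,j}(F))\neq0$.
\end{lm}

\begin{proof}
The cocycle relation shows that $\eta|_{G_M}$ vanishes on the image of the transfer from $G_F$. So $\zeta_p^\eta$ defines a character of $\cG$, trivial on $T(F_w)$ for the finite places $w\in S$. By Theorem \ref{t:heegner}, the $\Q(\zeta)$-vector space $B_{i,j}(M)\otimes\Q$ is non-zero for large $n$. The group $\Gal(M/F)$ acts on it semilinearly, so $B_{i,j}(F)$ is infinite.

Now $B_{i,j}(F)$ is a finitely generated module over $\Z[\zeta+\zeta^{-1}]$, in which $\varpi$ is not a unit. Hence $B_{i,j}(F)/\varpi\neq0$. This group is an extension of $\kappa(B_{i,j}(F))$ by a quotient of $\kappa(B_{i,j+1}(F))\subset\Sel_{i,j+1}$.
\end{proof}

\subsection{Auxiliary primes}\label{ss:aux}
A prime $q\notin S$ is \emph{auxiliary for} $E_i$ if it is inert in $M$ and the following conditions hold.
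\begin{itemize}
\item $\Frob_q$ has eigenvalues $1$ and $-1$ on $V_i$ if $p$ is odd, and is trivial on $V_i$ if $p=2$.
\item $\Frob_q$ has no eigenvalue $\pm1$ on $V_l$ for $l\neq i$.
\end{itemize}
Elements of $\Gal(\Omega/F)$ with these properties exist by (ind). For odd $p$, take elements of determinant $-1$ and non-zero trace on the $V_l$. For $p=2$, take elements of order $3$. When $p=2$, the \emph{type} of $q$ is $\xi(\Frob_q)\bmod 2$. It is determined in $\Gal(M'/F)$, so by (ind) either type can be prescribed.

A prime $q\notin S$ is \emph{silent} if it splits in $M$ and $\Frob_q=-1$ on every $V_i$, for odd $p$. For $p=2$, it is silent if $\Frob_q$ has order $3$ on every $V_i$.

If $q$ is silent, or auxiliary for a curve other than $E_i$, then $H^0(F_q,V_{i,j})=0$. Local duality and the Euler characteristic formula then give
\begin{equation}\label{e:silent}
H^1(F_q,V_{i,j})=0.
\end{equation}

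\begin{lm}\label{l:eta}
Let $Q$ be a finite set of auxiliary primes. There is an admissible $\eta$ which ramifies at every $q\in Q$, and elsewhere only at silent primes.
\end{lm}

\begin{proof}
For $q\in Q$, the norm of $q$ is congruent to $\eps(\Frob_q)$ modulo $p$. So $H^1(F_q,\F_p(\eps))$ contains a ramified class. We prescribe such a class at each $q\in Q$, and the zero class on $S$. Choose a finite set $R$ of silent primes such that every $\alpha\in H^1(F_{S\cup Q}/F,\mu_p\otimes\eps)$ which vanishes on $R$ vanishes at all silent primes. By Poitou--Tate duality for $S\cup Q\cup R$, it suffices to show that such an $\alpha$ vanishes on $Q$.

Let $\Omega_0=\Omega$ for odd $p$, and $\Omega_0=F(V)$ for $p=2$. Silence is a Frobenius condition in $\Omega_0/F$, and a silent Frobenius acts trivially on $\mu_p\otimes\eps$. If $\alpha$ were non-zero on $G_{\Omega_0}$, the Chebotarev density theorem would give a silent prime at which $\alpha$ is non-zero. So $\alpha$ is inflated from $\Gal(\Omega_0/F)$.

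For odd $p$, the central subgroup $\Gal(\Omega/F(V))$ acts on $\mu_p\otimes\eps$ through $\eps$, so $\alpha=0$. For $p=2$, $\alpha$ is a quadratic character of $\Gal(F(V)/F)$. A prime $q\in Q$ has Frobenius of odd order in this group, so $\alpha$ vanishes at $q$.
\end{proof}

Let $q$ be auxiliary for $E_i$. For odd $p$, the group $H^1(F_q,V_{i,j})$ is a plane with a non-degenerate symmetric pairing, and $H^1_\ur$ is an isotropic line. There is exactly one other isotropic line, which we denote by $H^1_\tr$.

\begin{lm}\label{l:local}
Let $q$ be auxiliary for $E_i$, and suppose that $\eta$ ramifies at $q$.
\begin{enumerate}
\item If $p$ is odd, then $\cL_{i,j,q}=H^1_\tr$ for all $j$.
\item If $p=2$, then $\cL_{i,j,q}=H^1(F_q,V_i)$ when $j \bmod 2$ is the type of $q$, and $\cL_{i,j,q}=0$ otherwise.
\end{enumerate}
\end{lm}

\begin{proof}
(1) By Lemma \ref{l:dual}, it suffices to find a ramified class in $\cL_{i,j,q}$. The group $G_{M_q}$ acts trivially on $V_i$, and $\xi$ vanishes on it. Write
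$$B_{i,j}[p^\infty]=(T_pE_i\otimes\Q(\zeta))/(T_pE_i\otimes\fp^j).$$
For $t\in T_pE_i$, put $y=t\otimes(1-\zeta)^j/(\zeta_p-1)$. As $\zeta_p-1$ divides $p$, the class of $y$ is fixed by $G_{M_q}$. If $\sigma$ lies in the inertia group $I_q$ and $\eta(\sigma)=1$, then $\sigma y-y=t\otimes(1-\zeta)^j$. Hence $\kappa$ maps $B_{i,j}(M_q)$ onto $\Hom(I_q,V_{i,j})$. Taking norms, and using that $p$ is odd, we see that $B_{i,j}(F_q)$ maps onto the Frobenius invariants of this space. These form a line.

(2) Inertia acts on $B_{i,j}[2^\infty]$ through a non-trivial quadratic character. So
$$B_{i,j}(F_q)[2^\infty]=V_i\otimes(\fp^j/2\fp^j)^{\Frob_q}.$$
The elements $(1-\zeta)^j\zeta^a$, for $a\in\Z/2^{n-1}$, form a basis of $\fp^j/2\fp^j$. Frobenius permutes them by $a\mapsto\xi(\Frob_q)-j-a$. There are $2^{n-2}+1$ orbits if $\xi(\Frob_q)-j$ is even, and $2^{n-2}$ orbits otherwise. Since $q\nmid2$, we get
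$$|\cL_{i,j,q}|=|V_i|\cdot\frac{|B_{i,j}(F_q)[2^\infty]|}{|B_{i,j+1}(F_q)[2^\infty]|},$$
which is $16$ in the first case and $1$ in the second. Finally, $|H^1(F_q,V_i)|=16$.
\end{proof}

\subsection{Points with prescribed local classes}\label{ss:points}
The conditions in Lemma \ref{l:local} do not involve $n$. This allows us to choose $\eta$ first and $n$ afterwards.

\begin{prop}\label{p:points}
For each $i\in I$, fix $j_i\in\Z/2$. Let $\cN$ be an infinite set of integers $n\geq2$ such that the subspaces
$$L_i=\bigoplus_{w\in S}\cL_{i,j_i,w}\subset W_{i,j_i},\qquad
L_i'=\bigoplus_{w\in S}\cL_{i,j_i+1,w}\subset W_{i,j_i+1}$$
are the same for all $n\in\cN$. Let $x_i\in L_i$ be non-zero. Then there is an admissible $\eta$ such that
$$x_i\in\loc_S\kappa(B_{i,j}(F))$$
for all large $n\in\cN$, all $i\in I$ and all $j\equiv j_i\pmod2$.
\end{prop}

\begin{proof}
Fix $i$, and drop it from the notation. Put $W=W_{i,j_i}$ and $W'=W_{i,j_i+1}$. Let $Q$ be a finite set of primes auxiliary for $E_i$. Define $\Sel(Q)\subset H^1(F,V_{i,j_i})$ and $\Sel'(Q)\subset H^1(F,V_{i,j_i+1})$ by the conditions $L$ and $L'$ on $S$, the conditions of Lemma \ref{l:local} on $Q$, and the unramified conditions elsewhere.

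Let $\eta$ be given by Lemma \ref{l:eta}, for $Q$ together with any primes auxiliary for the other curves. By \eqref{e:silent}, $\Sel(Q)$ and $\Sel'(Q)$ are then the groups $\Sel_{i,j_i}$ and $\Sel_{i,j_i+1}$, for every $n\in\cN$. So Lemma \ref{l:rank} shows that
\begin{equation}\label{e:notboth}
\Sel(Q)\text{ and }\Sel'(Q)\text{ are never both zero.}
\end{equation}
It suffices to find $Q$ such that
\begin{equation}\label{e:goal}
\Sel'(Q)=0,\qquad\Sel(Q)=\F_p\,c\quad\text{with }\loc_Sc=x.
\end{equation}
Indeed, we then apply Lemma \ref{l:eta} to the union of these sets over $i\in I$. By Lemma \ref{l:rank}, $\kappa(B_{i,j}(F))$ is a non-zero subspace of the line $\F_pc$ for large $n\in\cN$.

\step{The case $p=2$}
By Lemma \ref{l:cheb}, there is a finite set $Q$ of auxiliary primes of type $j_i$ such that $H^1(F_S/F,V)$ injects into $\bigoplus_{q\in Q}H^1(F_q,V)$. Then $\Sel'(Q)=0$. By Poitou--Tate duality, $H^1(F_{S\cup Q}/F,V)\to W$ is onto. So some $c\in\Sel(Q)$ has $\loc_Sc=x$.

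Suppose that $\Sel'(Q)=0$ and that $f:\Sel(Q)\to V$ is surjective. By Lemma \ref{l:cheb}, there is a new auxiliary prime $q$ of type $j_i+1$ at which the localisation of $\Sel(Q)$ is $f$. Then $\Sel(Q\cup\{q\})=\ker f$. Let $c'\in\Sel'(Q\cup\{q\})$. Its local pairings with $\Sel(Q)$ vanish away from $q$, by Lemma \ref{l:dual}. By reciprocity they also vanish at $q$. As $f$ is onto, $c'$ is unramified at $q$, and so $c'\in\Sel'(Q)=0$.

While $\dim\Sel(Q)\geq3$, we take this step with $f(c)=0$. It lowers the dimension by two and keeps $c$. We arrive at dimension $1$ or $2$. In dimension $2$, one more step would contradict \eqref{e:notboth}. So \eqref{e:goal} holds.

\step{The case of odd $p$}
The spaces $W$ and $W'$ carry non-degenerate symmetric pairings, and $L$ and $L'$ are Lagrangian by Lemma \ref{l:dual}. Both spaces are non-zero because $P\in S$.

Define $H(Q)$ and $H'(Q)$ as $\Sel(Q)$ and $\Sel'(Q)$, but with no condition on $S$. Their images $\Lambda(Q)\subset W$ and $\Lambda'(Q)\subset W'$ are Lagrangian, by Poitou--Tate duality. Call $Q$ \emph{good} if $\loc_S$ is injective on $H(Q)$ and on $H'(Q)$. The empty set is good by \eqref{e:inj}. For good $Q$ we have
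$$\Sel(Q)\simeq\Lambda(Q)\cap L,\qquad\Sel'(Q)\simeq\Lambda'(Q)\cap L'.$$

Call two Lagrangians \emph{adjacent} if they meet in a hyperplane of each. Let $Q$ be good, and let $\Lambda$ and $\Lambda'$ be adjacent to $\Lambda(Q)$ and $\Lambda'(Q)$. We claim that there is a good set $Q_1=Q\cup\{q\}$ with $\Lambda(Q_1)=\Lambda$ and $\Lambda'(Q_1)=\Lambda'$.

By Lemma \ref{l:cheb}, choose $q$ so that the kernels of $\loc_q$ on $H(Q)$ and $H'(Q)$ correspond to $\Lambda(Q)\cap\Lambda$ and $\Lambda'(Q)\cap\Lambda'$. The first kernel is also the kernel of $\loc_q$ on $H(Q_1)$. If $y\in H(Q_1)$ has $\loc_qy\neq0$, then $y$ pairs non-trivially at $q$ with $H(Q)$. By reciprocity, $\loc_Sy\notin\Lambda(Q)$. So $\loc_S$ is injective on $H(Q_1)$, and $\Lambda(Q_1)\cap\Lambda(Q)=\Lambda\cap\Lambda(Q)$. A hyperplane of a Lagrangian lies in exactly two Lagrangians, so $\Lambda(Q_1)=\Lambda$. The same argument applies to $H'(Q_1)$, and the claim follows.

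The adjacency graph of Lagrangians in $W$ is connected and has an edge. The parity of $\dim(\Lambda\cap L)$ changes along each edge. The same holds for $W'$ and $L'$. A path can be lengthened by two steps by retracing an edge. So, starting from $Q=\emptyset$, we can reach every pair $(\Lambda,\Lambda')$ for which
$$\dim(\Lambda\cap L)+\dim(\Lambda'\cap L')$$
has the initial parity. That parity is odd, since otherwise we could contradict \eqref{e:notboth}. We can therefore reach a pair with $\Lambda\cap L=\F_px$ and $\Lambda'\cap L'=0$. This gives \eqref{e:goal}.
\end{proof}

\section{The local-global principle}\label{s:proof}

In \S\ref{ss:relations} we turn the points of Proposition \ref{p:points} into zero-cycles. We deduce Theorem A in \S\ref{ss:thm} and Corollary A in \S\ref{ss:cor}.

\subsection{Relations among global zero-cycles}\label{ss:relations}
Let $Y$ be the Kummer variety of $E_1\times\dots\times E_g$ over a totally real field $F$. Let $I\subset\{1,\dots,g\}$ have at least two elements. Suppose that $M$, $P$, $w_0$ and $(E_i)_{i\in I}$ are as in \S\ref{ss:setup}. In particular, the curves are modular, and (spl), (Hg) and (ind) hold.

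\begin{thm}\label{t:main}
Let $\lambda_w:A_0(Y_{F_w})\to\F_p$ be homomorphisms, almost all zero, whose sum vanishes on $A_0(Y)$. Put $k_0=F_{w_0}$. Then $\lambda_{w_0}(\langle a_i\rangle_{k_0/k_0})=0$ for all points $a_i\in E_i(k_0)$, $i\in I$.
\end{thm}

\begin{proof}
Suppose that $\lambda_{w_0}(\langle a_i\rangle_{k_0/k_0})\neq0$. Choose $S$ as in \S\ref{ss:setup}, containing every $w$ with $\lambda_w\neq0$.

\step{Cycles from twisted points}
Fix $n\geq2$ and an admissible $\eta$. The set $Z=\mu_{p^n}\subset\cO$ is stable under \eqref{e:action}. For a field $k\supset F$, let $k_Z$ be the corresponding \'etale $k$-algebra. Thus $E_i(k_Z)$ is the group of $G_k$-equivariant maps $Z\to E_i(\bar k)$.

In $\Z[Z]=\Z[t]/(t^{p^n}-1)$, the functions with sum zero on each coset of $\mu_p$ form the ideal $(t^{p^{n-1}}-1)$. The natural equivariant map $\Z[Z]\to\cO$ sends this ideal isomorphically onto $\fp^{h}$, where $h=p^{n-1}$. Hence $B_{i,h}(k)$ is the subgroup of $E_i(k_Z)$ of maps with sum zero on each coset of $\mu_p$.

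Let $R_i\in B_{i,h}(k)$ for $i\in I$. For odd $p$, put
$$s((R_i))=\langle R_i\rangle_{k_Z/k}\in A_0(Y_k).$$
For $p=2$, put $\bar Z=Z/\pm1$ and write $k_Z=k_{\bar Z}[\sqrt d]$. The $R_i$ are anti-invariant under $z\mapsto-z$, so they are points of $E_i^d(k_{\bar Z})$. In this case put
$$s((R_i))=\langle R_i\rangle_{k_{\bar Z}/k}\in A_0(Y_k).$$
In both cases $s$ is multilinear and commutes with extension of $k$. We obtain a multilinear form
$$b_n:\prod_{i\in I}\Big(\bigoplus_{w\in S}B_{i,h}(F_w)\Big)\longrightarrow\F_p,\qquad
b_n((R_{i,w}))=\sum_{w\in S}\lambda_w\big(s((R_{i,w})_i)\big).$$
By assumption it vanishes on global points. The local identifications in \S\ref{ss:setup} are given by translations of $Z$ by elements of $\mu_p$. So they preserve $s$, and $b_n$ is independent of $\eta$.

\step{The form is non-zero}
Take $\eta=0$ and use points supported at $w_0$. The group $G_{k_0}$ acts on $Z$ by $z\mapsto z^{\eps(\sigma)}$.

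For $p=2$, let $R_i$ take the values $\pm a_i$ at $\pm1$ and vanish elsewhere. Then $s((R_i))=\langle a_i\rangle_{k_0/k_0}$.

For odd $p$, put $e_i=1$ for one index $i\in I$ and $e_i=2$ for the others. Let $R_i$ take the value $a_i$ at $\zeta^{\pm1}$, the value $-a_i$ at $(\zeta\zeta_p^{e_i})^{\pm1}$, and vanish elsewhere. The cosets of $\zeta$ and $\zeta^{-1}$ are distinct since $n\geq2$, and $R_i\in B_{i,h}(k_0)$. As $|I|\geq2$, only the orbit $\{\zeta^{\pm1}\}$ contributes to the symbol. So $s((R_i))=2\langle a_i\rangle_{k_0/k_0}$.

In both cases $b_n\neq0$.

\step{The leading term}
For a tuple $\mathbf j=(j_i)_{i\in I}$ of integers $j_i\geq h$, let $b_{n,\mathbf j}$ be the pull-back of $b_n$ along the isogenies $B_{i,j_i}\to B_{i,h}$. It is zero if $\fp^{j_i}\subset p\,\fp^h$ for some $i$, because that isogeny is then divisible by $p$. So we can choose $\mathbf j$ maximal, for the product order, with $b_{n,\mathbf j}\neq0$.

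By maximality, $b_{n,\mathbf j}$ vanishes whenever its $i$-th entry comes from $B_{i,j_i+1}$. It therefore factors through the Kummer maps, and gives a non-zero multilinear form $\bar b_n$ on $\prod_iL_i$, where $L_i=\bigoplus_{w\in S}\cL_{i,j_i,w}$. Choose $x_i\in L_i$ with $\bar b_n((x_i))\neq0$. Put $L_i'=\bigoplus_{w\in S}\cL_{i,j_i+1,w}$.

These data depend on $n$. But the groups $W_{i,j}$ are finite and independent of $n$. So the tuple $(j_i\bmod2,\,L_i,\,L_i',\,x_i)_{i\in I}$ is constant on an infinite set $\cN$. Proposition \ref{p:points} gives an admissible $\eta$, an integer $n\in\cN$ and global points $R_i\in B_{i,j_i}(F)$ with $\loc_S\kappa(R_i)=x_i$. Then
$$0=b_{n,\mathbf j}((R_i))=\bar b_n((x_i))\neq0,$$
a contradiction.
\end{proof}

\subsection{Proof of Theorem A}\label{ss:thm}
Let $Y$ be as in Theorem A and assume (big$_p$). Let $S_0$ consist of $2$, $p$ and the primes of bad reduction for $A$. By Lemmas \ref{l:good} and \ref{l:red}, it suffices to show that $A_0(Y)$ maps onto $\bigoplus_{v\in S_0}A_0(Y_v)/p$.

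Suppose that it does not. Then there are homomorphisms $\lambda_v:A_0(Y_v)\to\F_p$ for $v\in S_0$, not all zero, whose sum vanishes on $A_0(Y)$. By Lemma \ref{l:gen}, there are $v_0\in S_0$, a finite extension $k_0/\Q_{v_0}$, an element $d_0\in k_0^\times$, a set $I$ with $|I|\geq2$ and points $a_i\in E_i^{d_0}(k_0)$ such that
\begin{equation}\label{e:nonzero}
\lambda_{v_0}(\langle a_i\rangle_{k_0/\Q_{v_0}})\neq0.
\end{equation}

\step{Choice of fields}
Weak approximation for the coefficients of a polynomial, together with Krasner's lemma, gives a totally real field $F$ with the following properties.
\begin{itemize}
\item $F\otimes\Q_{v_0}\simeq k_0\times k_0\times\Q_{v_0}^3$. In particular, $[F:\Q]$ is odd.
\item The other primes in $S_0$ split completely in $F$.
\item Some prime outside $S_0$ is totally ramified in $F$.
\end{itemize}
The last property makes $F$ linearly disjoint from $\Q(A[p])$. Let $w_0$ and $w_0'$ be the places given by the two factors $k_0$. Let $P$ be a place above $p$ other than these, so that $F_P=\Q_p$. Choose $d\in F^\times$ in the square class of $d_0$ at both $w_0$ and $w_0'$. The Kummer variety of $\prod_iE_i^d$ is $Y_F$.

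Choose a CM quadratic extension $M/F$ as follows. It is inert at $w_0$ and $w_0'$. It is split at every other place which lies above $S_0$ or at which some $E_i^d$ has bad reduction. It is ramified at one further finite place. Then (spl) holds.

\step{Modularity and the sign}
The curves $E_i$ are modular over $\Q$ \cite{BCDT}. Every newform of weight at least $2$ has a base change to every totally real field \cite[Thm.~1.2]{Di}. So the $E_i^d$ are modular over $F$. The set $\Sigma(E_i^d)$ is contained in $\{w_0,w_0'\}$. The local curves and the local quadratic extensions at these two places are isomorphic, so it contains both or neither. As $[F:\Q]$ is odd, (Hg) holds.

\step{Independence}
Let $p$ be odd. Let $H$ and $H^d$ be the images of $G_F$ acting on $A[p]$ and on $A^d[p]$. We have $\pm H^d=\pm H$, so these two groups have the same commutator subgroup. That subgroup contains $-1$, since $-1$ is a commutator in $\SL_2(\F_p)$. Hence $H^d=H\supset\prod_i\SL_2(\F_p)$. Moreover, $M$ ramifies at a place where $F(A^d[p])$ does not. So (ind) holds.

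Let $p=2$. Then $A^d[2]=A[2]$ and $\Gal(F(A[2])/F)=\SL_2(\F_2)^g$. Suppose that the biquadratic extension $M'/F$ meets $F(A[2])$ non-trivially. Then it contains $\sqrt D$, where $D\in\Q^\times$ is the product of the discriminants of a non-empty set of the $E_i$. The quadratic field $\Q(\sqrt D)$ ramifies at some prime $\ell\in S_0$. Choose a place $w\mid\ell$ other than $P$, $w_0$ and $w_0'$. Then $F_w=\Q_\ell$, so $w$ ramifies in $F(\sqrt D)$. But $w$ splits in $M$, and $M'/M$ is unramified outside $P$. This contradiction proves (ind).

\step{Conclusion}
Put $\lambda_w=\lambda_v\circ N_{F_w/\Q_v}$ for $w\mid v\in S_0$, and $\lambda_w=0$ otherwise. Norms commute with localisation, so $\sum_w\lambda_w$ vanishes on $A_0(Y_F)$. Theorem \ref{t:main}, applied to the curves $E_i^d$, gives
$$\lambda_{v_0}(\langle a_i\rangle_{k_0/\Q_{v_0}})=\lambda_{w_0}(\langle a_i\rangle_{k_0/k_0})=0.$$
This contradicts \eqref{e:nonzero}. \qed

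\subsection{Proof of Corollary A}\label{ss:cor}
Jones \cite{Jo} proves that, for $100\%$ of pairs of elliptic curves over $\Q$, the adelic Galois image contains the commutator subgroup of
$$\{(\gamma_1,\gamma_2)\in\GL_2(\widehat\Z)^2:\det\gamma_1=\det\gamma_2\}.$$
So, for $100\%$ of $g$-tuples, every pair of factors satisfies (big$_p$) for all $p\geq5$. For such $p$ the group $\SL_2(\F_p)$ is perfect. A subgroup of a product of perfect groups which maps onto each pair of factors is the whole product \cite[Lem.~5.2.2]{Ri}. Applied to the commutator subgroup of the Galois image, this gives (big$_p$) for the $g$-tuple. For $p=2$ and $p=3$, the generic $g$-tuple has geometric monodromy group $\SL_2(\F_p)^g$. So (big$_2$) and (big$_3$) hold for $100\%$ of $g$-tuples, by the quantitative form of Hilbert's irreducibility theorem.

The explicit surface is the Kummer surface of the curves $y^2+y=x^3-x$ and $y^2+y=x^3+x^2$, whose discriminants are $37$ and $-43$. Both have surjective mod $p$ representation for every $p$ \cite[\S5.5]{Se}. Given $p$, choose $\ell\in\{37,43\}$ different from $p$. Some element of inertia at $\ell$ acts as a non-trivial transvection on the $p$-torsion of one curve, and trivially on that of the other. Its conjugates generate one factor $\SL_2(\F_p)$. Surjectivity for the other curve then gives (big$_p$). \qed

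\begin{remark}
The local groups in Theorem A need not vanish. Let $g=2$, let $p$ be odd and let $v\equiv1\pmod p$ be a prime. Suppose that both curves are Tate curves over $\Q_v$ whose parameters are $p$-th powers. Then $\mu_p$ is a direct summand of $E_i[p]$, and $E_i(\Q_v)$ maps onto $H^1(\Q_v,\mu_p)$. The pull-back of $\langle a_1,a_2\rangle_{\Q_v/\Q_v}$ to $A$ is $2([a_1]-[0])\times([a_2]-[0])$. The component of its \'etale cycle class in $H^2(\Q_v,\mu_p^{\otimes2})$ is, up to sign, twice the Hilbert symbol of $a_1$ and $a_2$. Hence $A_0(Y_v)/p\neq0$.

These conditions are $v$-adically open, so a positive proportion of pairs satisfy them at any given finite set of such primes. Thus $\prod_vA_0(Y_v)/p$ has unbounded dimension among the surfaces covered by Theorem A(2).
\end{remark}

\end{document}
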